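\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\def\N{{\mathbb{N}}} \def\R{{\mathbb{R}}} \def\E{{\mathbb{E}}}
\def\cE{{\mathcal{E}}} \def\cG{{\mathcal{G}}} \def\cH{{\mathcal{H}}}
\def\cK{{\mathcal{K}}} \def\cR{{\mathcal{R}}} \def\cS{{\mathcal{S}}} \def\cU{{\mathcal{U}}}
\newcommand\Prob{\operatorname{Prob}}
\newcommand\dist{\operatorname{dist}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\SU{\operatorname{SU}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ent}{\mathsf{h}}

\begin{document}
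\title{Superrigidity for Bernoulli shifts of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bernoulli shifts of lattices in center-free simple Lie groups other than $\PSL_{2}(\R)$. For lattices with Property (T), theorems of Popa and Ioana say that these actions are superrigid for cocycles with countable target, for orbit equivalence, and for isomorphism of crossed products. We prove the same in all remaining cases, namely for the groups locally isomorphic to $\SO(n,1)$, $n\geq 3$, or $\SU(n,1)$, $n\geq 2$. The main step is a stability theorem for almost invariant sections of countable bundles. It also gives cocycle superrigidity for hyperbolic groups whose boundary cannot be separated by two points, and for finitely generated exact groups with no tempered cohomology in degree one.
\end{abstract}

\maketitle

\section{Introduction}
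The subject of this paper is the extent to which a Bernoulli shift can be recovered from its orbits. Let $\Gamma$ be a countably infinite group, and let $(X_{0},\mu_{0})$ be a standard probability space which is not a point mass. The \emph{Bernoulli shift} with this base is the action of $\Gamma$ on $(X,\mu)=(X_{0},\mu_{0})^{\Gamma}$ given by $(gx)_{h}=x_{g^{-1}h}$. It is essentially free, ergodic, and probability measure-preserving (pmp). We will call a free, ergodic, pmp action $\Gamma\actson (X,\mu)$
\begin{itemize}
\item \emph{cocycle superrigid} if every measurable cocycle $c\colon \Gamma\times X\to H$ into a \emph{countable} group $H$ has the form $c(g,x)=a(gx)\delta(g)a(x)^{-1}$, with $\delta\colon\Gamma\to H$ a homomorphism and $a\colon X\to H$ measurable,
\item \emph{OE-superrigid} if every free pmp action of a countable group which is orbit equivalent to it is conjugate to it (via an isomorphism of the acting groups),
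\item \emph{W$^{*}$-superrigid} if every free, ergodic, pmp action of a countable group whose crossed product is isomorphic to $L^{\infty}(X)\rtimes\Gamma$ is conjugate to it.
\end{itemize}

Popa proved that the Bernoulli shifts of $\Gamma$ are cocycle superrigid when $\Gamma$ has Property (T) \cite{Popa07}, and when $\Gamma$ is the product of a nonamenable group and an infinite group \cite{Popa08}. His theorems allow a larger class of targets, denoted $\cU_{\mathrm{fin}}$, which includes the compact metrizable groups. They have been extended to $L^{2}$-rigid groups \cite{PS}, to nonamenable inner amenable groups \cite{TD}, and to lattices in products \cite{BTD}. Ioana showed that Bernoulli shifts of icc groups with Property (T) are W$^{*}$-superrigid \cite{Ioana11}. In the other direction, Peterson and Sinclair \cite{PS} showed that a positive first $\ell^{2}$-Betti number produces circle-valued cocycles which do not untwist. This led to Popa's problem of proving superrigidity for nonamenable groups with $\beta_{1}^{(2)}(\Gamma)=0$ (see \cite[Introduction]{BTD} and \cite{IoanaICM}).

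Lattices in simple Lie groups are a basic test case. Their first $\ell^{2}$-Betti number vanishes unless the ambient group is locally isomorphic to $\PSL_{2}(\R)$. However, lattices in $\SO(n,1)$ and $\SU(n,1)$ have the Haagerup property, and their infinite subgroups have amenable centralizers, so neither of Popa's mechanisms is available. As far as we know, none of the three properties above has been established for a Bernoulli shift of any such lattice. Our main result settles this case.

\begin{thm}\label{thm: lattices}
Let $G$ be a connected, noncompact, simple Lie group with trivial center which is not isomorphic to $\PSL_{2}(\R)$, and let $\Gamma\leq G$ be a lattice. Then every Bernoulli shift of $\Gamma$ is
\begin{enumerate}[(i)]
\item cocycle superrigid,
\item OE-superrigid,
\item W$^{*}$-superrigid.
\end{enumerate}
\end{thm}

For instance, the theorem applies to the fundamental group of every orientable hyperbolic $3$-manifold of finite volume. One has to exclude $\PSL_{2}(\R)$: it contains $\mathbb{F}_{2}$ as a lattice, and the Bernoulli shifts of $\mathbb{F}_{2}$ are all orbit equivalent \cite{BowenOE} without all being conjugate \cite{BowenF}.

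The new cases of Theorem \ref{thm: lattices} come from a more general statement. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation.

\begin{thm}\label{thm: general}
Let $\Gamma$ be a finitely generated, nonamenable group which satisfies one of the following.
\begin{enumerate}[(a)]
\item \label{item: boundary} $\Gamma$ is hyperbolic relative to a finite, possibly empty, family of finitely generated, one-ended, proper subgroups, and its boundary $Z$ has the property that $Z\setminus F$ is connected whenever $|F|\leq 2$.
\item \label{item: tempered} $\Gamma$ is exact, and $H^{1}(\Gamma,\pi)=0$ for every tempered unitary representation $\pi$.
\end{enumerate}
Then every Bernoulli shift of $\Gamma$ is cocycle superrigid. If $\Gamma$ has no nontrivial finite normal subgroup, then these actions are OE-superrigid. If moreover $\Gamma$ is hyperbolic, then they are W$^{*}$-superrigid.
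\end{thm}

Condition (\ref{item: boundary}) covers the hyperbolic groups whose boundary is a sphere of dimension at least two, a Sierpi\'{n}ski carpet, or a Menger curve. In particular, it covers random groups at every density in $(0,1/2)$, by \cite{DGP}. Condition (\ref{item: tempered}) is a strengthening of the hypothesis in Popa's problem. For a finitely presented group, $\beta_{1}^{(2)}(\Gamma)=0$ means that the Laplacian on $\ell^{2}$ one-cochains is injective, and (\ref{item: tempered}) holds if $\Gamma$ is exact and this Laplacian is invertible.

In Popa's argument, Property (T) is used to show that two nearby cocycles are cohomologous. We obtain this from the next theorem. A \emph{countable bundle} over $X$ is a $\Gamma$-space $Y$ with an equivariant, countable-to-one map onto $X$. The \emph{energy} $\cE(\phi)$ of a section $\phi\colon X\to Y$ is the measure of the set on which $\phi$ fails to be equivariant under some generator. See Section \ref{sec: bundles} for the precise definitions.

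\begin{thm}\label{thm: stability}
Let $\Gamma$ be as in Theorem \ref{thm: general}, and let $\Gamma\actson (X,\mu)$ be a Bernoulli shift. Then there are $\varepsilon_{0},C>0$ with the following property. If $\phi$ is a section of a countable bundle over $X$ and $\cE(\phi)\leq\varepsilon_{0}$, then there is an invariant section which agrees with $\phi$ off a set of measure at most $C\cE(\phi)$.
\end{thm}

Our approach comes from Hayes' work on coamenability for inclusions $\cS\leq\cR$ of equivalence relations \cite{Hayes}. There the space of cosets $\cR/\cS$ is treated as a countable bundle, and almost invariance in $L^{2}(\cR/\cS)$ is turned into information about individual fibers in two ways. First, an invariant mean with the correct marginal on the base disintegrates into a global invariant mean \cite[Theorem 3.5]{Hayes}. Second, spectral gap on the base forces the fiberwise norms of an almost invariant vector to be nearly constant \cite[Proposition 5.1]{Hayes}. We use both, at the scale of the energy.

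The difficulty is that our groups may have many unitary representations with almost invariant vectors, so we must use that the base is Bernoulli. A section of small energy defines a random partition of $\Gamma$ whose walls are sparse. Dividing the law of this partition by the energy and passing to a limit, we obtain an invariant Radon measure $m$ on the space of nontrivial partitions. An entropy computation produces an invariant mean with marginal $m$, and thus a global invariant mean $\ell^{\infty}(\Gamma)\to L^{\infty}(m)$. Under (\ref{item: boundary}), this forces almost every wall to have at most two limit points, so that it cannot separate the boundary. Under (\ref{item: tempered}), it forces the associated representation to be tempered. In both cases we conclude that a certain limiting cocycle is bounded. It follows that a fixed number of random walk steps makes the section much closer to invariant. The result of this averaging is only a field of probability measures, but control of its fiberwise norms allows us to round it to a section with half the energy. We then iterate.

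Several ingredients have antecedents. Fr\k{a}czyk \cite[Theorem 1.9]{Fraczyk} proved that sparse factor of i.i.d.\ subsets of an exact group are approximately hyperfinite. Proposition \ref{prop: mean} is a form of this phenomenon, and the credit for the phenomenon belongs to him. We prove the form we need by revealing coordinates in a random order, a device used for entropy inequalities by Cs\'{o}ka, Harangi and Vir\'{a}g \cite{CHV}. The principle that amenable objects in negative curvature see at most two boundary points appears in \cite{Adams,BowenHyp}, and is related to \cite[Lemma 2.3]{BS}. Rescaling almost invariant vectors to get a cocycle is familiar from \cite{Shalom}, and the iteration resembles the decoding of expander codes \cite{SS}. Finally, the passage from Theorem \ref{thm: stability} to Theorem \ref{thm: general} follows Popa's deformation and untwisting method \cite{Popa07} (see also \cite{Furman}).

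\subsection{Remark}
The restriction to countable targets cannot be removed from Theorem \ref{thm: general}. The fundamental group of a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary satisfies (\ref{item: boundary}), and the circle-valued cocycles of \cite{PS} exist for it. We also make no claim about the relative version of superrigidity, over an arbitrary pmp action, which is studied in \cite{BTD}. In particular, our methods do not answer the following.

\begin{problem}
For which lattices in $\SO(n,1)$ and $\SU(n,1)$ does Theorem \ref{thm: lattices} (i) hold with all targets in $\cU_{\mathrm{fin}}$?
\end{problem}

\subsection{Organization of the paper}
Section \ref{sec: prelim} fixes notation and recalls the facts we use about relatively hyperbolic groups. In Section \ref{sec: means}, we define sparse limits and construct their invariant means. In Section \ref{sec: stability}, we reduce Theorem \ref{thm: stability} to the statement that every sparse limit is bounded. This statement is proved under (\ref{item: boundary}) in Section \ref{sec: boundary}, and under (\ref{item: tempered}) in Section \ref{sec: cohomology}. Theorems \ref{thm: lattices} and \ref{thm: general} are deduced in Section \ref{sec: superrigidity}.

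\tableofcontents

\section{Preliminaries}\label{sec: prelim}

\subsection{Notation and standing conventions}
Throughout, $\Gamma$ is a finitely generated, nonamenable group, $S$ is a finite symmetric generating set with $e\in S$, and $\Gamma\actson(X,\mu)$ is a Bernoulli shift. We fix a free ultrafilter $\cU$ on $\N$, and a symmetric $\nu\in\Prob(\Gamma)$ with support $S$ and $\nu(e)\geq 1/2$. For a unitary representation $\pi$, put $\pi(\nu)=\sum_{g}\nu(g)\pi(g)$. Then $0\leq\pi(\nu)\leq 1$, and $\pi(\nu)^{k}$ converges strongly to the projection onto the invariant vectors.

For a function $f$ on any $\Gamma$-space, we write $(gf)(x)=f(g^{-1}x)$ and $Pf=\sum_{g}\nu(g)\,gf$. Let $\rho$ be the norm of $P$ on $\ell^{2}(\Gamma)$. Kesten's theorem gives $\rho<1$. The Koopman representation on the mean zero functions in $L^{2}(X)$ is contained in a multiple of the regular representation, so
\begin{equation}\label{eqn: gap}
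\left\|Pf-\int f\,d\mu\right\|_{2}\leq\rho\left\|f-\int f\,d\mu\right\|_{2}\textnormal{ for all $f\in L^{2}(X)$.}
\end{equation}

We use the mass-transport principle in the following form. If $\Gamma$ preserves a $\sigma$-finite measure $m$, and $F(g,h,\omega)\geq 0$ is measurable and invariant under the diagonal action, then
\begin{equation}\label{eqn: mtp}
\int\sum_{g\in\Gamma}F(e,g,\omega)\,dm(\omega)=\int\sum_{g\in\Gamma}F(g,e,\omega)\,dm(\omega).
\end{equation}
This is immediate from $F(e,g,\omega)=F(g^{-1},e,g^{-1}\omega)$.

\subsection{Countable bundles}\label{sec: bundles}
\begin{defn}
A \emph{countable bundle} over $X$ is a standard Borel $\Gamma$-space $Y$, together with an equivariant, countable-to-one Borel map from $Y$ onto an invariant conull subset of $X$. We write $Y_{x}$ for the fiber over $x$. A \emph{section} is a measurable map $\phi$ with $\phi(x)\in Y_{x}$ almost everywhere. Its \emph{energy} is
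\[\cE(\phi)=\mu(\{x:s\phi(s^{-1}x)\neq\phi(x)\textnormal{ for some $s\in S$}\}).\]
We call $\phi$ \emph{invariant} if $\cE(\phi)=0$. For sections $\phi,\psi$, we set $\dist(\phi,\psi)=\mu(\{x:\phi(x)\neq\psi(x)\})$.
\end{defn}

The function $g\mapsto\mu(\{x:g\phi(g^{-1}x)\neq\phi(x)\})$ is subadditive. Hence changing $S$ changes $\cE$ by at most a bounded factor, and it is enough to prove Theorem \ref{thm: stability} for one choice of $S$.

We give $Y$ the invariant measure $E\mapsto\int|E\cap Y_{x}|\,d\mu(x)$, and write $\lambda_{Y}$ for the resulting representation on $L^{2}(Y)$. For $\zeta\in L^{2}(Y)$, we let $\zeta_{x}\in\ell^{2}(Y_{x})$ be its restriction to $Y_{x}$. A section $\phi$ defines a unit vector $\xi$ by $\xi_{x}=\delta_{\phi(x)}$, and then $(\lambda_{Y}(g)\xi)_{x}=\delta_{g\phi(g^{-1}x)}$.

\begin{example}
Let $\cR$ be the orbit equivalence relation of $\Gamma\actson X$, and let $\cS\leq\cR$. The space $\cR/\cS$ of \cite{Hayes} is the bundle whose fiber over $x$ is the set of $\cS$-classes in $[x]_{\cR}$. It has the section $x\mapsto[x]_{\cS}$. For this section, Theorem \ref{thm: stability} says that a subrelation which nearly contains the generators agrees with $\cR$ on a set of nearly full measure.
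\end{example}

\begin{example}\label{example: cocycles}
Let $c,c'\colon\Gamma\times X\to H$ be cocycles into a countable group. Then $X\times H$ is a countable bundle for the action
\[g(x,h)=(gx,c(g,x)hc'(g,x)^{-1}).\]
It has an invariant section exactly when $c$ and $c'$ are cohomologous. The section $x\mapsto(x,e)$ has energy at most $\sum_{s\in S}\mu(\{x:c(s,x)\neq c'(s,x)\})$.
\end{example}

\subsection{Background on relatively hyperbolic groups}\label{sec: rel hyp}
Suppose that $\Gamma$ is hyperbolic relative to infinite, finitely generated, proper subgroups $\Gamma_{1},\cdots,\Gamma_{r}$, and choose $S$ so that $S\cap\Gamma_{i}$ generates $\Gamma_{i}$ for each $i$. The sets $g\Gamma_{i}$ are called \emph{peripheral cosets}. The \emph{cusped graph} $\cG$ of Groves and Manning is obtained from the Cayley graph by attaching a combinatorial horoball along each peripheral coset. When $r=0$, it is the Cayley graph. We write $|a-b|$ for the distance in $\cG$. The following facts are standard, see \cite[Section 3]{GM} and \cite{Bowditch,Hruska}.
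\begin{itemize}
\item $\cG$ is a connected, locally finite, Gromov hyperbolic graph on which $\Gamma$ acts by isometries. Its Gromov boundary $Z$ is the (Bowditch) boundary referred to in Theorem \ref{thm: general}.
\item The closure of $\Gamma$ in the Gromov compactification is $\overline{\Gamma}=\Gamma\sqcup Z$. This is a compact metrizable $\Gamma$-space with no finite orbit.
\item If a path in $\cG$ joins two distinct points of $\Gamma$ and has no other vertex in $\Gamma$, then its endpoints are adjacent in the Cayley graph or lie in a common peripheral coset.
\item The horoballs are uniformly quasiconvex, each has exactly one limit point in $Z$, and a bounded set meets only finitely many of them.
\end{itemize}
For $T\subseteq\Gamma$, let $\Lambda(T)=\overline{T}\cap Z$ be its \emph{limit set}. Fix a compatible metric $d$ on $\overline{\Gamma}$, and for $v\in\Gamma$ put $d_{v}(a,b)=d(v^{-1}a,v^{-1}b)$. Each $d_{v}$ is a compatible metric, and $d_{gv}(ga,gb)=d_{v}(a,b)$. If the Gromov products $(a_{n}|b_{n})_{e}$ tend to infinity, then $d(a_{n},b_{n})\to 0$. Thus for every $\eta>0$ there is an $R>0$ such that for all $v,a,b\in\Gamma$,
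\begin{equation}\label{eqn: visibility}
d_{v}(a,b)\geq\eta\quad\textnormal{implies}\quad|a-b|\geq|a-v|+|v-b|-R.
\end{equation}

\section{Invariant means for sparse limits}\label{sec: means}

Let $\Omega\subseteq\{0,1\}^{\Gamma\times\Gamma}$ be the space of equivalence relations on $\Gamma$ with at least two classes. It is the complement of one point in a compact, totally disconnected, metrizable space, and $\Gamma$ acts on it by left translation. We write $\thicksim_{\omega}$ for the relation $\omega\in\Omega$, and define its \emph{wall} to be
\[W(\omega)=\{g\in\Gamma:g\not\thicksim_{\omega}gs\textnormal{ for some $s\in S$}\}.\]
Then $W(\omega)\neq\varnothing$ and $W(g\omega)=gW(\omega)$. Let $\cK$ be the countable ring of compact open subsets of $\Omega$. It contains the sets
\[A=\{\omega:e\in W(\omega)\},\qquad A_{g}=\{\omega:e\not\thicksim_{\omega}g\}.\]
The translates of $A$ cover $\Omega$, so each $K\in\cK$ is covered by finitely many of them. By compactness, every finitely additive function $\cK\to[0,\infty)$ extends uniquely to a Radon measure on $\Omega$.

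A section $\phi$ of a countable bundle assigns to almost every $x\in X$ an equivalence relation $\omega_{\phi}(x)$ on $\Gamma$, in which $g$ and $h$ are related when $g\phi(g^{-1}x)=h\phi(h^{-1}x)$. This relation may have a single class. The map $\omega_{\phi}$ is equivariant, and $\cE(\phi)=\mu(\omega_{\phi}^{-1}(A))$.

\begin{defn}\label{defn: sparse limit}
Let $\phi_{n}$ be sections of countable bundles $Y_{n}$ over $X$ whose energies $\varepsilon_{n}=\cE(\phi_{n})$ lie in $(0,1)$ and tend to zero. Set $\omega_{n}=\omega_{\phi_{n}}$. A Radon measure $m$ on $\Omega$ is the \textbf{sparse limit} of $(\phi_{n})_{n}$ if
\[m_{n}(K):=\frac{\mu(\omega_{n}^{-1}(K))}{\varepsilon_{n}}\to_{n\to\infty}m(K)\textnormal{ for all $K\in\cK$.}\]
We say that $m$ is \textbf{bounded} if $\sup_{g\in\Gamma}m(A_{g})<\infty$.
\end{defn}

Since $m_{n}(gA)=1$ for all $g$, the sequence $(m_{n}(K))_{n}$ is bounded for each $K\in\cK$. So every sequence of sections as above has a subsequence with a sparse limit. A sparse limit is $\Gamma$-invariant and has $m(A)=1$. We first observe that it inherits the spectral gap of the base.

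\begin{prop}\label{prop: limit gap}
If $m$ is a sparse limit, then $P$ has norm at most $\rho$ on $L^{2}(\Omega,m)$.
\end{prop}

\begin{proof}
Let $f$ be locally constant and compactly supported, and set $f_{n}=f\circ\omega_{n}$, with $f_{n}(x)=0$ when $\omega_{n}(x)\notin\Omega$. By (\ref{eqn: gap}),
\[\|Pf_{n}\|_{2}\leq\rho\|f_{n}\|_{2}+\left|\int f_{n}\,d\mu\right|.\]
The last term is $O(\varepsilon_{n})$. Dividing by $\varepsilon_{n}^{1/2}$ and letting $n\to\infty$ gives $\|Pf\|_{L^{2}(m)}\leq\rho\|f\|_{L^{2}(m)}$. Such functions are dense in $L^{2}(m)$.
\end{proof}

To construct a mean, we distribute the information carried by an event among the coordinates of $X$. Set $\ent(t)=-t\log t$ for $t>0$, and $\ent(0)=0$.

\begin{lem}\label{lem: information}
One can assign to each measurable $B\subseteq X$ a nonnegative $J_{B}\in\ell^{1}(\Gamma)$, depending only on $B$ modulo null sets, so that:
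\begin{enumerate}[(i)]
\item \label{item: mass} $\|J_{B}\|_{1}=\ent(\mu(B))$,
\item \label{item: equivariant} $J_{gB}=gJ_{B}$ for all $g\in\Gamma$,
\item \label{item: subadditive} $J_{B\cup B'}\leq J_{B}+J_{B'}$ pointwise, whenever $B$ and $B'$ are disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Call $B$ \emph{local} if it depends only on the coordinates in some finite set $F\subseteq\Gamma$. We begin with this case. For $T\subseteq\Gamma$, let $p_{T}$ be the conditional expectation of $1_{B}$ given the coordinates in $T$, and let $I(T)=\int p_{T}\log p_{T}\,d\mu$. By independence, $p_{T}=p_{T\cap F}$. Let $(U_{g})_{g\in\Gamma}$ be independent uniform variables in $[0,1]$, and set $T_{v}=\{g:U_{g}<U_{v}\}$. Define
\[J_{B}(v)=\E\left[I(T_{v}\cup\{v\})-I(T_{v})\right]=\E\int p_{T_{v}\cup\{v\}}\log\frac{p_{T_{v}\cup\{v\}}}{p_{T_{v}}}\,d\mu,\]
where the integrand is zero when $p_{T_{v}\cup\{v\}}=0$. The two expressions agree because $p_{T}$ is the conditional expectation of $p_{T\cup\{v\}}$ given the coordinates in $T$.

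Jensen's inequality gives $J_{B}\geq 0$, and $J_{B}$ vanishes off $F$. For almost every $(U_{g})_{g}$, the sum over $v\in F$ of the differences above telescopes to $I(F)-I(\varnothing)=\ent(\mu(B))$. This proves (\ref{item: mass}). Item (\ref{item: equivariant}) holds because $T_{gv}$ and $gT_{v}$ have the same law. Since $p_{T}$ is additive in $B$, item (\ref{item: subadditive}) follows from the log-sum inequality
\[(a+a')\log\frac{a+a'}{b+b'}\leq a\log\frac{a}{b}+a'\log\frac{a'}{b'}.\]

If $B,B'$ are disjoint local sets with measures $t,t'$, then (\ref{item: mass}) and (\ref{item: subadditive}) give
\[\|J_{B\cup B'}-J_{B}\|_{1}\leq\|J_{B}+J_{B'}-J_{B\cup B'}\|_{1}+\|J_{B'}\|_{1}=\ent(t)-\ent(t+t')+2\ent(t').\]
This tends to zero with $t'$, uniformly in $t$. Comparing two arbitrary local sets with their intersection, we see that $J$ is uniformly continuous for the metric $\mu(B_{1}\Delta B_{2})$. It therefore extends continuously to all measurable sets. The three properties pass to the extension, since disjoint measurable sets can be approximated by disjoint local sets.
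\end{proof}

At very small measures $\ent$ is nearly linear, so (\ref{item: subadditive}) is nearly an equality. This gives a mean with marginal $m$, which we disintegrate as in the proof of \cite[Theorem 3.5]{Hayes}.

\begin{prop}\label{prop: mean}
Let $m$ be a sparse limit. Then there is a unital, positive, $\Gamma$-equivariant linear map $\Phi\colon\ell^{\infty}(\Gamma)\to L^{\infty}(\Omega,m)$.
\end{prop}

\begin{proof}
For $K\in\cK$, let $\theta_{n}(K)=J_{\omega_{n}^{-1}(K)}/\ent(\varepsilon_{n})$. From $\ent(st)=s\ent(t)+t\ent(s)$, we get
\[\|\theta_{n}(K)\|_{1}=\frac{\ent(\varepsilon_{n}m_{n}(K))}{\ent(\varepsilon_{n})}=m_{n}(K)+\frac{\ent(m_{n}(K))}{\log(1/\varepsilon_{n})}\to_{n\to\infty}m(K).\]
If $K,K'\in\cK$ are disjoint, then $\theta_{n}(K)+\theta_{n}(K')-\theta_{n}(K\cup K')$ is nonnegative. Its $\ell^{1}$-norm thus converges to $m(K)+m(K')-m(K\cup K')=0$. It follows that
\[M(K,f)=\lim_{n\to\cU}\sum_{v\in\Gamma}\theta_{n}(K)(v)f(v),\qquad K\in\cK,\ f\in\ell^{\infty}(\Gamma),\]
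is finitely additive in $K$. It is also positive and linear in $f$, and satisfies
\[M(K,1)=m(K),\qquad M(gK,gf)=M(K,f).\]
For $f\geq 0$, the function $M(\cdot,f)$ extends to a Radon measure which is at most $\|f\|_{\infty}m$. By the Radon-Nikodym theorem and linearity, for every $f\in\ell^{\infty}(\Gamma)$ there is a unique $\Phi(f)\in L^{\infty}(\Omega,m)$ with $M(K,f)=\int_{K}\Phi(f)\,dm$ for all $K\in\cK$. The required properties of $\Phi$ follow from those of $M$.
\end{proof}

\section{Stability of sections and spectral gap}\label{sec: stability}

In this section, we show that the conclusion of Theorem \ref{thm: stability} holds as soon as all sparse limits are bounded. We start with the rounding step, which is a quantitative use of the argument in \cite[Proposition 5.1]{Hayes}.

\begin{lem}\label{lem: rounding}
Let $Y$ be a countable bundle over $X$. Suppose that $\zeta\in L^{2}(Y)$ has $\zeta_{x}\in\Prob(Y_{x})$ for almost every $x$, and that $\zeta_{x}$ is a point mass for all $x$ in a set of measure at least $1/2$. Let $\psi$ be a section such that $\zeta_{x}$ attains its maximum at $\psi(x)$ for almost every $x$. Then
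\[\cE(\psi)\leq C_{1}\max_{s\in S}\|\lambda_{Y}(s)\zeta-\zeta\|_{2}^{2},\qquad\textnormal{where }C_{1}=|S|\left(\frac{576}{(1-\rho)^{2}}+4\right).\]
\end{lem}

Such a section $\psi$ always exists, by the Lusin-Novikov theorem.

\begin{proof}
Set $\delta=\max_{s\in S}\|\lambda_{Y}(s)\zeta-\zeta\|_{2}$, $f(x)=\|\zeta_{x}\|_{2}$, and $t=\int f\,d\mu$. Since $\|(\lambda_{Y}(s)\zeta)_{x}\|_{2}=f(s^{-1}x)$, we have $\|sf-f\|_{2}\leq\delta$ for $s\in S$. Hence $\|Pf-f\|_{2}\leq\delta$, and (\ref{eqn: gap}) gives $\|f-t\|_{2}\leq\delta/(1-\rho)$. As $f=1$ on a set of measure at least $1/2$, we also have $|1-t|\leq\sqrt{2}\|f-t\|_{2}$. Thus $\|f-1\|_{2}\leq 3\delta/(1-\rho)$, and the set $B=\{x:f(x)\leq 7/8\}$ has
\[\mu(B)\leq\frac{576\,\delta^{2}}{(1-\rho)^{2}}.\]
For $x\notin B$, we have $\zeta_{x}(\psi(x))\geq f(x)^{2}>3/4$.

Suppose that $x\notin\bigcup_{s\in S}sB$, and that $s\psi(s^{-1}x)\neq\psi(x)$ for some $s\in S$. Then the probability measures $\zeta_{x}$ and $(\lambda_{Y}(s)\zeta)_{x}$ give mass greater than $3/4$ to different points. So their distance in $\ell^{2}(Y_{x})$ is greater than $1/2$. For each $s$, this happens on a set of measure at most $4\delta^{2}$. Altogether, $\cE(\psi)\leq|S|(\mu(B)+4\delta^{2})$.
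\end{proof}

Let $m$ be the sparse limit of $(\phi_{n})_{n}$, with notation as in Definition \ref{defn: sparse limit}. Let $\xi^{(n)}\in L^{2}(Y_{n})$ be the unit vector defined by $\phi_{n}$, and write $\lambda_{n}=\lambda_{Y_{n}}$. For almost every $x$,
\begin{equation}\label{eqn: fiber norm}
\|(\lambda_{n}(g)\xi^{(n)}-\xi^{(n)})_{x}\|_{2}^{2}=2\cdot 1_{\omega_{n}^{-1}(A_{g})}(x).
\end{equation}
Let $(\cH,\pi)$ be the ultraproduct along $\cU$ of the representations $(L^{2}(Y_{n}),\lambda_{n})$. By (\ref{eqn: fiber norm}), we may define
\begin{equation}\label{eqn: cocycle}
b(g)=\left(\varepsilon_{n}^{-1/2}(\lambda_{n}(g)\xi^{(n)}-\xi^{(n)})\right)_{n}\in\cH.
\end{equation}
Then $b(gh)=b(g)+\pi(g)b(h)$ and $\|b(g)\|^{2}=2m(A_{g})$. A cocycle for a unitary representation is bounded exactly when it is a coboundary \cite[Proposition 2.2.9]{BHV}. Thus $m$ is bounded if and only if $b$ is a coboundary.

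\begin{prop}\label{prop: criterion}
Suppose that every sparse limit is bounded. Then the conclusion of Theorem \ref{thm: stability} holds for $\Gamma\actson(X,\mu)$.
\end{prop}

\begin{proof}
We first establish the following.

\emph{Claim: there is an $N\in\N$ so that for every section $\phi$ of a countable bundle with $\cE(\phi)\leq 1/N$, there is a section $\psi$ of the same bundle with $\cE(\psi)\leq\cE(\phi)/2$ and $\dist(\phi,\psi)\leq N\cE(\phi)$.}

If not, then there are $N_{n}\to\infty$ and sections $\phi_{n}$ for which the assertion fails with $N=N_{n}$. Their energies $\varepsilon_{n}$ are positive and tend to zero. Passing to a subsequence, we may assume that they have a sparse limit. By hypothesis, there is a $w\in\cH$ with $b(g)=\pi(g)w-w$ for all $g$.

For $k\in\N$, let $\zeta^{(n,k)}=\lambda_{n}(\nu)^{k}\xi^{(n)}$. For $s\in S$, the sequence $\varepsilon_{n}^{-1/2}(\lambda_{n}(s)\zeta^{(n,k)}-\zeta^{(n,k)})$ represents the vector
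\[\sum_{g}\nu^{*k}(g)(b(sg)-b(g))=(\pi(s)-1)\pi(\nu)^{k}w.\]
This vector tends to zero as $k\to\infty$, because $\pi(\nu)^{k}w$ converges to an invariant vector. We may therefore fix a $k$ so that
\begin{equation}\label{eqn: improved}
\max_{s\in S}\|\lambda_{n}(s)\zeta^{(n,k)}-\zeta^{(n,k)}\|_{2}^{2}\leq\frac{\varepsilon_{n}}{2C_{1}}
\end{equation}
for infinitely many $n$. Now
\[\zeta^{(n,k)}_{x}=\sum_{g}\nu^{*k}(g)\delta_{g\phi_{n}(g^{-1}x)}\]
is a probability measure. It equals $\delta_{\phi_{n}(x)}$ unless $\omega_{n}(x)\in\bigcup_{g\in S^{k}}gA$, and this event has measure at most $|S|^{k}\varepsilon_{n}$. Choose an $n$ satisfying (\ref{eqn: improved}) with $|S|^{k}\varepsilon_{n}\leq 1/2$ and $N_{n}\geq|S|^{k}$. Applying Lemma \ref{lem: rounding} to $\zeta^{(n,k)}$, we obtain a section $\psi$ with $\cE(\psi)\leq\varepsilon_{n}/2$ and $\dist(\phi_{n},\psi)\leq|S|^{k}\varepsilon_{n}\leq N_{n}\varepsilon_{n}$. This contradicts the choice of $\phi_{n}$, and the claim follows.

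Now let $\cE(\phi)\leq 1/N$. Applying the claim repeatedly, we find sections $\psi_{0}=\phi,\psi_{1},\psi_{2},\cdots$ with
\[\cE(\psi_{j})\leq 2^{-j}\cE(\phi),\qquad\dist(\psi_{j},\psi_{j+1})\leq 2^{-j}N\cE(\phi).\]
By the Borel-Cantelli lemma, the sequence $\psi_{j}(x)$ is eventually constant for almost every $x$. Its limit $\psi$ is a section with $\dist(\psi_{j},\psi)\to 0$ and $\dist(\phi,\psi)\leq 2N\cE(\phi)$. Finally, $\cE(\psi)\leq\cE(\psi_{j})+|S|\dist(\psi_{j},\psi)$ for all $j$, so $\psi$ is invariant.
\end{proof}

\section{Sparse limits and the boundary}\label{sec: boundary}

Throughout this section, $\Gamma$ satisfies condition (\ref{item: boundary}) of Theorem \ref{thm: general}, and we use the notation of Section \ref{sec: rel hyp}. Our goal is to show that every sparse limit is bounded.

\subsection{Limit sets of walls}
Proposition \ref{prop: mean} will let us choose a boundary point equivariantly. Such a point organizes any well separated subset of $\Gamma$ into a forest. The next lemma shows that a vertex of this forest has a child in every occupied direction away from the chosen point.

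Fix $\eta>0$, and let $R$ be as in (\ref{eqn: visibility}). Let $z\in Z$, and let $V\subseteq\Gamma$ be a set with $|u-v|>R$ for all distinct $u,v\in V$. For distinct $u,v\in V$, we say that $v$ is an \emph{ancestor} of $u$ if $d_{v}(u,z)\geq 4\eta$.

\begin{lem}\label{lem: parents}
With the above notation, the following hold.
\begin{enumerate}[(i)]
\item \label{item: parent exists} If $u\in V$ has an ancestor, then it has a unique ancestor $p(u)$ which minimizes $|u-p(u)|$.
\item \label{item: child exists} If $u,v\in V$ are distinct and $d_{v}(u,z)\geq 5\eta$, then there is a $u'\in V$ with $p(u')=v$ and $d_{v}(u,u')<\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v,w\in V$ be distinct, and let $a\in\Gamma$. If $d_{w}(a,v)\geq\eta$, then (\ref{eqn: visibility}) gives $|a-v|>|a-w|$. This inequality cannot also hold with $v$ and $w$ exchanged, so
\begin{equation}\label{eqn: dichotomy}
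d_{w}(a,v)<\eta\quad\textnormal{or}\quad d_{v}(a,w)<\eta.
\end{equation}
Letting $a\to z$, we obtain
\begin{equation}\label{eqn: dichotomy at infinity}
d_{w}(z,v)\leq\eta\quad\textnormal{or}\quad d_{v}(z,w)\leq\eta.
\end{equation}

(\ref{item: parent exists}): Suppose that $v,w$ are distinct ancestors of $u$ with $|u-w|\leq|u-v|$. If $d_{v}(z,w)\leq\eta$, then $d_{v}(u,w)\geq 3\eta$, and so $|u-w|>|u-v|$, which is false. Hence $d_{w}(z,v)\leq\eta$ by (\ref{eqn: dichotomy at infinity}). It follows that $d_{w}(u,v)\geq 3\eta$, so $|u-v|\geq|u-w|+|w-v|-R$. We have shown that
\begin{equation}\label{eqn: two ancestors}
d_{w}(z,v)\leq\eta,\qquad|u-w|<|u-v|,\qquad|w-v|<|u-v|.
\end{equation}
In particular, distinct ancestors of $u$ lie at distinct integer distances from $u$.

(\ref{item: child exists}): We follow the sequence $u_{0}=u$, $u_{i+1}=p(u_{i})$. We claim that as long as $u_{0},\cdots,u_{i}$ are all different from $v$, the point $u_{i+1}$ is defined and
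\begin{equation}\label{eqn: induction}
d_{v}(u,u_{i})<\eta,\qquad d_{u_{i+1}}(u,u_{i})<\eta.
\end{equation}
The first inequality implies that $v$ is an ancestor of $u_{i}$, and hence that $u_{i+1}$ is defined. The claim is clear for $i=0$.

Assume it for $i$, and suppose that $w=u_{i+1}$ is not $v$. Since $w$ is an ancestor of $u_{i}$, the second inequality in (\ref{eqn: induction}) gives $d_{w}(u,z)>3\eta$. By (\ref{eqn: dichotomy}) with $a=u$, it follows that
\begin{equation}\label{eqn: propagate}
d_{y}(u,w)<\eta\textnormal{ for every $y\in V\setminus\{w\}$ with $d_{w}(z,y)\leq\eta$.}
\end{equation}
Applying (\ref{eqn: two ancestors}) to the ancestors $v,w$ of $u_{i}$, we see that (\ref{eqn: propagate}) applies to $y=v$. This is the first inequality for $i+1$, so $u_{i+2}$ is defined. As $u_{i+2}$ is an ancestor of $w$, (\ref{eqn: dichotomy at infinity}) shows that (\ref{eqn: propagate}) applies to $y=u_{i+2}$. This is the second inequality for $i+1$, and the claim is proved.

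By (\ref{eqn: two ancestors}), the integers $|u_{i}-v|$ are strictly decreasing. So there is a first $i$ with $u_{i+1}=v$, and we take $u'=u_{i}$.
\end{proof}

\begin{prop}\label{prop: two points}
If $m$ is a sparse limit, then $|\Lambda(W(\omega))|\leq 2$ for $m$-almost every $\omega$.
\end{prop}

\begin{proof}
Fix $z_{0}\in Z$. Sending $f\in C(Z)$ to the function $g\mapsto f(gz_{0})$ defines a unital, positive, equivariant map $C(Z)\to\ell^{\infty}(\Gamma)$. We compose it with the map $\Phi$ of Proposition \ref{prop: mean}. Since $C(Z)$ is separable, the composition is given by a measurable, almost everywhere equivariant map $\omega\mapsto\beta_{\omega}\in\Prob(Z)$. Thus
\[d\widetilde{m}(\omega,z,U)=dm(\omega)\,d\beta_{\omega}(z)\,dU\]
is an invariant $\sigma$-finite measure on $\Omega\times Z\times[0,1]^{\Gamma}$, where $dU$ is the product of Lebesgue measures.

Suppose that the proposition fails. For $\eta>0$, let $W_{\eta}(\omega)$ be the set of $v\in W(\omega)$ such that $\Lambda(W(\omega))$ contains three points whose pairwise $d_{v}$-distances exceed $10\eta$. By invariance of $m$, we can fix an $\eta$ with $m(\{\omega:e\in W_{\eta}(\omega)\})>0$. Let $R$ be as in (\ref{eqn: visibility}), and set
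\[V=\{v\in W_{\eta}(\omega):U_{v}>U_{g}\textnormal{ for all $g\in\Gamma$ with $0<|v-g|\leq R$}\}.\]
The set $V$ depends equivariantly on $(\omega,z,U)$, and distinct points of $V$ are at distance greater than $R$. Since balls in $\cG$ are finite,
\[0<\widetilde{m}(e\in V)\leq m(A)=1.\]

We next check that $\Lambda(V)=\Lambda(W(\omega))$ almost everywhere on the set where $V\neq\varnothing$. For $w\in W(\omega)$, let $q(w)$ be the point of $V$ nearest to $w$, with ties broken by the labels $U$. Send unit mass from $w$ to $q(w)$. The integral of the mass leaving $e$ is at most $m(A)=1$, so (\ref{eqn: mtp}) shows that $q$ is almost everywhere finite-to-one. Now let $w_{j}\in W(\omega)$ converge to a point of $Z$, and fix $v_{0}\in V$. Then $|q(w_{j})-v_{0}|\to\infty$ and $|w_{j}-q(w_{j})|\leq|w_{j}-v_{0}|$. So the Gromov product $(w_{j}|q(w_{j}))_{v_{0}}$ is at least $|q(w_{j})-v_{0}|/2$. Hence $q(w_{j})$ has the same limit as $w_{j}$, as required.

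Let $v\in V$. At least two of the three points in the definition of $W_{\eta}(\omega)$ are at $d_{v}$-distance greater than $5\eta$ from $z$. These points lie in $\Lambda(V)$, so there are $u_{1},u_{2}\in V\setminus\{v\}$ with $d_{v}(u_{j},z)>5\eta$ for $j=1,2$, and $d_{v}(u_{1},u_{2})>10\eta$. By Lemma \ref{lem: parents} (\ref{item: child exists}), there are at least two points $u'\in V$ with $p(u')=v$.

Finally, let each $u\in V$ which has an ancestor send unit mass to $p(u)$. This rule is equivariant, so (\ref{eqn: mtp}) gives $\widetilde{m}(e\in V)\geq 2\widetilde{m}(e\in V)$. This is a contradiction.
\end{proof}

\subsection{The dominant class}
We now use the connectivity assumptions in (\ref{item: boundary}) to show that one class of the partition contains nearly all of $\Gamma$.

\begin{lem}\label{lem: dominant}
Let $\omega\in\Omega$ have $|\Lambda(W(\omega))|\leq 2$. Then $\omega$ has a unique class whose complement $D(\omega)$ in $\Gamma$ has finite limit set. Moreover, $\nu^{*k}(D(\omega))\to_{k\to\infty}0$.
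\end{lem}

\begin{proof}
Write $W=W(\omega)$, and let $z\in Z\setminus\Lambda(W)$. We claim that $z$ has a neighborhood in $\overline{\Gamma}$ which meets only one class. Otherwise, there are $a_{n},b_{n}\in\Gamma$ converging to $z$ with $a_{n}\not\thicksim_{\omega}b_{n}$. Geodesics in $\cG$ from $a_{n}$ to $b_{n}$ converge uniformly to $z$. Replacing $a_{n},b_{n}$ by two inequivalent consecutive visits of such a geodesic to $\Gamma$, we may assume that they are adjacent in the Cayley graph, or lie in a common peripheral coset $Q_{n}$. After passing to a subsequence, we are in one of the following cases.
\begin{itemize}
\item The points $a_{n},b_{n}$ are adjacent for all $n$. Then $a_{n}\in W$, so $z\in\Lambda(W)$.
\item The cosets $Q_{n}$ are pairwise distinct. Their horoballs are uniformly quasiconvex and leave every bounded set, so the $Q_{n}$ converge uniformly to $z$. Each $Q_{n}$ is connected in the Cayley graph and meets two classes, so it meets $W$. Again $z\in\Lambda(W)$.
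\item The cosets $Q_{n}$ are all equal to some $Q$. Then $\Lambda(Q)=\{z\}$, so $Q\cap W$ is finite. Since $Q$ is one-ended, all but finitely many of its points lie in a single component of $Q\setminus W$, and hence in a single class. Thus $a_{n}\thicksim_{\omega}b_{n}$ for large $n$.
\end{itemize}
Each case is contradictory, which proves the claim.

We obtain a locally constant map from $Z\setminus\Lambda(W)$ to the set of classes of $\omega$. Its domain is nonempty and connected, so it has a single value. The complement $D$ of this class has $\Lambda(D)\subseteq\Lambda(W)$. Uniqueness holds because the complements of two different classes cover $\Gamma$, and $Z$ is infinite.

Since $\nu(e)\geq 1/2$, we have $\|\nu^{*(k+1)}-\nu^{*k}\|_{1}\to 0$. So every weak$^{*}$ cluster point $\sigma\in\Prob(\overline{\Gamma})$ of $(\nu^{*k})_{k}$ satisfies $\nu*\sigma=\sigma$. If $\sigma$ had an atom, then its atoms of largest mass would form a finite invariant subset of $\overline{\Gamma}$. Hence $\sigma$ has no atoms, and it gives mass zero to the countable closed set $\overline{D}$. By the portmanteau theorem, $\nu^{*k}(D)\to 0$.
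\end{proof}

\begin{prop}\label{prop: bounded boundary}
If $\Gamma$ satisfies (\ref{item: boundary}), then every sparse limit is bounded.
\end{prop}

\begin{proof}
Let $m$ be a sparse limit. By Proposition \ref{prop: two points} and Lemma \ref{lem: dominant}, the set $D(\omega)$ is defined for almost every $\omega$, and $D(g\omega)=gD(\omega)$. Let $f(\omega)=1_{D(\omega)}(e)$. This function is measurable, since $1-f(\omega)$ is the limit of the $\nu^{*k}$-measures of the class of $e$. We have
\[(P^{k}f)(\omega)=\nu^{*k}(D(\omega))\to_{k\to\infty}0\]
almost everywhere. If $\omega\notin A$, then $S$ lies in a single class, so $|f-Pf|\leq 1_{A}$. Hence, almost everywhere,
\[f=\sum_{k=0}^{\infty}P^{k}(f-Pf)\leq\sum_{k=0}^{\infty}P^{k}1_{A}.\]
Proposition \ref{prop: limit gap} now gives $\int f\,dm=\|f\|_{L^{2}(m)}^{2}\leq(1-\rho)^{-2}$. If $e\not\thicksim_{\omega}g$, then at least one of $e,g$ lies in $D(\omega)$. Thus $m(A_{g})\leq 2(1-\rho)^{-2}$ for every $g\in\Gamma$.
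\end{proof}

\section{Sparse limits and tempered cohomology}\label{sec: cohomology}

We turn to condition (\ref{item: tempered}). We need one fact about exact groups. If $\Gamma$ is exact, then its translation action on $\ell^{\infty}(\Gamma)$ is amenable, so the full and reduced crossed products of $\ell^{\infty}(\Gamma)$ by $\Gamma$ coincide \cite[Theorems 5.1.7 and 4.3.4]{BO}. In particular, the unitary representation of $\Gamma$ in any unital covariant representation of $\ell^{\infty}(\Gamma)$ is tempered.

\begin{prop}\label{prop: bounded tempered}
If $\Gamma$ satisfies (\ref{item: tempered}), then every sparse limit is bounded.
\end{prop}

\begin{proof}
Let $m$ be a sparse limit, and let $\cH,\pi,b$ be as in (\ref{eqn: cocycle}). For $K\in\cK$, let $E_{K}$ be the projection on $\cH$ which, in the $n$th coordinate, restricts a vector to the fibers over $\omega_{n}^{-1}(K)$. The map $K\mapsto E_{K}$ is finitely additive, $E_{K}E_{K'}=E_{K\cap K'}$, and $\pi(g)E_{K}\pi(g)^{*}=E_{gK}$. By (\ref{eqn: fiber norm}),
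\begin{equation}\label{eqn: spectral measure}
E_{A_{g}}b(g)=b(g),\qquad\|E_{K}b(g)\|^{2}=2m(K\cap A_{g}).
\end{equation}
Let $\cH_{0}$ be the closed span of $\{E_{K}b(g):K\in\cK,g\in\Gamma\}$. It contains the range of $b$, and is invariant under every $E_{K}$. It is also invariant under $\pi$, since $\pi(h)E_{K}b(g)=E_{hK}(b(hg)-b(h))$. Write $\pi_{0}$ for the restriction of $\pi$ to $\cH_{0}$.

The projections $E_{K}$ define a nondegenerate representation of $C_{0}(\Omega)$ on $\cH_{0}$. By (\ref{eqn: spectral measure}), its spectral measure vanishes on $m$-null sets. So it extends to a unital $*$-homomorphism $L^{\infty}(\Omega,m)\to B(\cH_{0})$ which is covariant with respect to $\pi_{0}$. Composing with the map of Proposition \ref{prop: mean}, we obtain a unital positive map $\Psi\colon\ell^{\infty}(\Gamma)\to B(\cH_{0})$ with $\Psi(gf)=\pi_{0}(g)\Psi(f)\pi_{0}(g)^{*}$. It is completely positive because its domain is commutative.

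On the Stinespring space $\ell^{\infty}(\Gamma)\otimes_{\Psi}\cH_{0}$, the formula $g(f\otimes w)=gf\otimes\pi_{0}(g)w$ defines a unitary representation which is covariant for the action of $\ell^{\infty}(\Gamma)$. This representation is tempered by exactness, and it contains $\pi_{0}$ as the subspace $1\otimes\cH_{0}$. So $\pi_{0}$ is tempered. By hypothesis, $b$ is a coboundary, and hence $m$ is bounded.
\end{proof}

Let us justify the comment on finitely presented groups made in the introduction. The Laplacian on one-cochains of the Cayley $2$-complex is a matrix $\Delta_{1}=d_{0}d_{0}^{*}+d_{1}^{*}d_{1}$ over the group ring. If it is invertible in the regular representation, then it is invertible as a matrix over $C^{*}_{r}(\Gamma)$, and hence in every tempered representation $\pi$. Since $\Delta_{1}$ commutes with $d_{1}^{*}d_{1}$, every one-cocycle $\alpha$ for $\pi$ then equals $d_{0}d_{0}^{*}\Delta_{1}^{-1}\alpha$. Thus $H^{1}(\Gamma,\pi)=0$.

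\begin{proof}[Proof of Theorem \ref{thm: stability}]
Every sparse limit is bounded, by Proposition \ref{prop: bounded boundary} or Proposition \ref{prop: bounded tempered}. Now apply Proposition \ref{prop: criterion}.
\end{proof}

\section{Superrigidity}\label{sec: superrigidity}

It remains to deduce the main theorems. The arguments in this section are due to Popa \cite{Popa07}, with Theorem \ref{thm: stability} taking the place of Property (T). They are short for countable targets, so we give them in full.

\subsection{Cocycle superrigidity}

\begin{lem}\label{lem: drop variable}
Let $X_{1},X_{2}$ be Bernoulli shifts of $\Gamma$, let $H$ be a countable set, and let $F\colon X_{1}\times X_{2}\to H$ be measurable. Suppose that there are permutations $\alpha(g,x_{1})$ of $H$ with
\[F(gx_{1},gx_{2})=\alpha(g,x_{1})F(x_{1},x_{2})\]
for all $g\in\Gamma$ and almost every $(x_{1},x_{2})$. Then $F$ agrees almost everywhere with a function of $x_{1}$.
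\end{lem}

\begin{proof}
The set $\{(x_{1},x_{2},x_{2}'):F(x_{1},x_{2})=F(x_{1},x_{2}')\}$ is invariant modulo null sets. It has positive measure because $H$ is countable. Since $X_{1}\times X_{2}\times X_{2}$ is a Bernoulli shift, it is ergodic, and so this set is conull.
\end{proof}

\begin{prop}\label{prop: cocycle}
If $\Gamma$ is as in Theorem \ref{thm: general}, then every Bernoulli shift of $\Gamma$ is cocycle superrigid.
\end{prop}

\begin{proof}
Let $c\colon\Gamma\times X\to H$ be a cocycle into a countable group. Consider the Bernoulli shift $\widetilde{X}=X\times X\times[0,1]^{\Gamma}$. For $t\in[0,1]$, define $r_{t}\colon\widetilde{X}\to X$ by
\[r_{t}(x,y,U)_{g}=\begin{cases}y_{g},&\textnormal{ if $U_{g}<t$,}\\ x_{g},&\textnormal{ if $U_{g}\geq t$.}\end{cases}\]
Each $r_{t}$ is equivariant and measure-preserving, so $c_{t}(g,\widetilde{x})=c(g,r_{t}(\widetilde{x}))$ is a cocycle on $\widetilde{X}$.

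Given $\varepsilon>0$, there is a finite $T\subseteq\Gamma$ such that for each $s\in S$, the function $c(s,\cdot)$ agrees off a set of measure $\varepsilon$ with a function of the coordinates in $T$. Then $c_{t}(s,\cdot)$ and $c_{t'}(s,\cdot)$ agree off a set of measure at most $2\varepsilon+|T||t-t'|$. We apply Theorem \ref{thm: stability} to $\widetilde{X}$ and the bundle of Example \ref{example: cocycles}. It gives a $\tau>0$ such that $c_{t}$ and $c_{t'}$ are cohomologous whenever $|t-t'|\leq\tau$. Hence $c_{0}$ and $c_{1}$ are cohomologous. In other words, there is a measurable $F\colon\widetilde{X}\to H$ with
\begin{equation}\label{eqn: cohomologous}
F(gx,gy,gU)=c(g,x)F(x,y,U)c(g,y)^{-1}
\end{equation}
almost everywhere.

By Lemma \ref{lem: drop variable}, $F$ does not depend on $U$. The function $F'(x,x',y)=F(x,y)F(x',y)^{-1}$ satisfies
\[F'(gx,gx',gy)=c(g,x)F'(x,x',y)c(g,x')^{-1},\]
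so the same lemma shows that $F'$ does not depend on $y$. Fixing a typical $x'$, we find measurable $a,a'\colon X\to H$ with $F(x,y)=a(x)a'(y)$ almost everywhere. Now (\ref{eqn: cohomologous}) reads
\[a(gx)^{-1}c(g,x)a(x)=a'(gy)c(g,y)a'(y)^{-1}.\]
One side depends only on $x$ and the other only on $y$, so both are almost everywhere equal to some $\delta(g)\in H$. The cocycle identity shows that $\delta$ is a homomorphism.
\end{proof}

\subsection{Orbit equivalence and von Neumann algebras}
We use the following theorem of Popa and Vaes \cite[Theorem 1.1]{PV}. Let $\Gamma$ be a nonelementary hyperbolic group, or a lattice in a connected, noncompact, rank one simple Lie group with finite center. Then for every free, ergodic, pmp action $\Gamma\actson X$, the algebra $L^{\infty}(X)$ is the unique Cartan subalgebra of $L^{\infty}(X)\rtimes\Gamma$ up to unitary conjugacy. By Singer's theorem \cite{Singer}, an isomorphism of crossed products which matches their Cartan subalgebras yields an orbit equivalence. So for these groups, OE-superrigidity implies W$^{*}$-superrigidity.

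\begin{proof}[Proof of Theorem \ref{thm: general}]
Cocycle superrigidity is Proposition \ref{prop: cocycle}. By the preceding paragraph, it only remains to prove OE-superrigidity when $\Gamma$ has no nontrivial finite normal subgroup.

Let $H\actson(X,\mu)$ be a free pmp action with the same orbits as $\Gamma$. Define a cocycle $c\colon\Gamma\times X\to H$ by $gx=c(g,x)x$, and write $c(g,x)=a(gx)\delta(g)a(x)^{-1}$. After removing an invariant null set, we may assume that both actions are free and that these identities hold everywhere. Then $\Theta(x)=a(x)^{-1}x$ satisfies
\[\Theta(gx)=\delta(g)\Theta(x).\]
Choose $h\in H$ so that $B=a^{-1}(\{h\})$ has positive measure. The map $\Theta$ is injective on $B$ and constant on the orbits of $\ker\delta$. So the sets $gB$ for $g\in\ker\delta$ are pairwise disjoint. Thus $\ker\delta$ is finite, and therefore trivial.

If $\Theta(x')=\Theta(x)$, then $x'=gx$ for some $g\in\Gamma$. Freeness of the $H$-action gives $\delta(g)=e$, so $x'=x$. Hence $\Theta$ is injective. It is given piecewise by elements of $H$, so it preserves $\mu$ and has conull image. Consequently, for $h\in H$ and almost every $x$, we have $h\Theta(x)=\Theta(gx)=\delta(g)\Theta(x)$ for some $g\in\Gamma$. So $\delta$ is surjective, and $(\Theta,\delta)$ is a conjugacy.
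\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lattices}]
The lattice $\Gamma$ is finitely generated and nonamenable. By the Borel density theorem it is icc, so it has no nontrivial finite normal subgroup. If $G$ has real rank at least two, then $\Gamma$ has Property (T), and the theorem is due to Popa \cite{Popa07} and Ioana \cite{Ioana11}.

Suppose that $G$ has real rank one. Since $G$ is not isomorphic to $\PSL_{2}(\R)$, its symmetric space has dimension $n\geq 3$. The action of $\Gamma$ on this space is geometrically finite, with full limit set. Thus $\Gamma$ is hyperbolic relative to representatives of its conjugacy classes of maximal parabolic subgroups, and its boundary is the visual sphere $S^{n-1}$ (see \cite{Bowditch}). Each maximal parabolic subgroup acts properly and cocompactly on a horosphere, which is homeomorphic to $\R^{n-1}$. As $n-1\geq 2$, these subgroups are finitely generated and one-ended, and the complement of at most two points in $S^{n-1}$ is connected. So $\Gamma$ satisfies condition (\ref{item: boundary}). Items (i) and (ii) follow from Theorem \ref{thm: general}, and (iii) follows from (ii) and the theorem of Popa and Vaes.
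\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} S.~Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology \textbf{33} (1994).

\bibitem{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001).

\bibitem{Bowditch} B.~H.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem{BowenF} L.~Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. (2) \textbf{171} (2010).

\bibitem{BowenOE} L.~Bowen, \emph{Orbit equivalence, coinduced actions and free products}, Groups Geom. Dyn. \textbf{5} (2011).

\bibitem{BowenHyp} L.~Bowen, \emph{Equivalence relations that act on bundles of hyperbolic spaces}, Ergodic Theory Dynam. Systems \textbf{38} (2018).

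\bibitem{BTD} L.~Bowen and R.~Tucker-Drob, \emph{Superrigidity, measure equivalence, and weak Pinsker entropy}, arXiv:1805.03552.

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^{*}$-algebras and finite-dimensional approximations}, American Mathematical Society, 2008.

\bibitem{CHV} E.~Cs\'{o}ka, V.~Harangi, and B.~Vir\'{a}g, \emph{Entropy and expansion}, Ann. Inst. Henri Poincar\'{e} Probab. Stat. \textbf{56} (2020).

\bibitem{DGP} F.~Dahmani, V.~Guirardel, and P.~Przytycki, \emph{Random groups do not split}, Math. Ann. \textbf{349} (2011).

\bibitem{Fraczyk} M.~Fr\k{a}czyk, \emph{Infinitesimal containment and sparse factors of iid}, arXiv:2512.09301.

\bibitem{Furman} A.~Furman, \emph{On Popa's cocycle superrigidity theorem}, Int. Math. Res. Not. IMRN (2007).

\bibitem{GM} D.~Groves and J.~F.~Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. \textbf{168} (2008).

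\bibitem{Hayes} B.~Hayes, \emph{Coamenability and cospectral radius for orbit equivalence relations}, arXiv preprint, October 2024.

\bibitem{Hruska} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{Ioana11} A.~Ioana, \emph{W$^{*}$-superrigidity for Bernoulli actions of property (T) groups}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem{IoanaICM} A.~Ioana, \emph{Rigidity for von Neumann algebras}, Proceedings of the ICM 2018, arXiv:1712.00151.

\bibitem{PS} J.~Peterson and T.~Sinclair, \emph{On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems \textbf{32} (2012).

\bibitem{Popa07} S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007).

\bibitem{Popa08} S.~Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. \textbf{21} (2008).

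\bibitem{PV} S.~Popa and S.~Vaes, \emph{Unique Cartan decomposition for II$_{1}$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014).

\bibitem{Shalom} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000).

\bibitem{Singer} I.~M.~Singer, \emph{Automorphisms of finite factors}, Amer. J. Math. \textbf{77} (1955).

\bibitem{SS} M.~Sipser and D.~A.~Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory \textbf{42} (1996).

\bibitem{TD} R.~Tucker-Drob, \emph{Invariant means and the structure of inner amenable groups}, Duke Math. J. \textbf{169} (2020).

\end{thebibliography}

\end{document}
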